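\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ext}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Gaussian fluctuations of loop-erased random walk\\ in the natural parametrization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study local statistics of chordal loop-erased random walk on a square grid of mesh $1/n$. Examples are the number of turns, the number of self-contacts, and the number of lattice points within a fixed number of steps of the path. We prove that every local statistic of the unoriented path equals a constant times the length, up to an error of order $n^{5/8}$. Jointly with the path, the rescaled error converges to a Brownian motion that runs in the natural time of SLE$_2$ and is independent of the curve. We determine exactly when its variance vanishes.

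The main step is a second-order one-point estimate. At distance $r$ from the boundary of any simply connected domain, the mean of a local observable is a fixed multiple of the Green's function up to $O(r^{-7/4}\log r)$. It comes from expanding the signed determinant of Bene\v{s}, Lawler and Viklund.
\end{abstract}

\tableofcontents

\section{Introduction and outline of proof}

\subsection{Introduction}

Chordal loop-erased random walk (LERW) is the simple path that remains when the loops of a random walk excursion between two boundary points are removed in the order in which they appear. In the plane its first-order behavior is understood. Lawler, Schramm and Werner \cite{LSW} proved that its shape converges to SLE$_2$. Bene\v{s}, Lawler and Viklund \cite{BLV} found the asymptotics of the probability that it uses a given edge. Starting from that result, Lawler and Viklund \cite{LV} proved that the rescaled number of steps converges to the $5/4$-dimensional Minkowski content of the curve, its natural parametrization \cite{LR}.

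The number of steps is only one of many local clocks. One can count turns instead, or self-contacts, or, as in the definition of Minkowski content, the points of a neighborhood of the path. What do these counts see that the naturally parametrized SLE$_2$ curve does not? We show that, to leading order, they see an independent white noise on the curve.

Here is the precise statement. A \emph{local observable} of range $k$ is a real function $f(\eta,x)$ of a self-avoiding walk $\eta$ and a vertex $x\in\eta$ that depends only on the set of unoriented edges of $\eta-x$ lying in $[-k,k]^2$. It may see several strands of the path.

Let $D$ be a bounded simply connected domain with analytic boundary and two distinct marked boundary points. Let $(A_n,a_n,b_n)$ be the approximation of $nD$ in $\Z^2$ used in \cite{LV}, and let $\eta=[\eta_0,\ldots,\eta_T]$ be LERW in $A_n$ from $a_n$ to $b_n$. The theorem of \cite{LV} gives a constant $c_*>0$ such that, with $N=c_*n^{5/4}$, the curve
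\[
\gamma_n(t)=n^{-1}\eta_{\lfloor Nt\rfloor\wedge T}
\]
and its duration $T/N$ converge in law to $\gamma(\cdot\wedge\Theta)$ and $\Theta$. Here $\gamma$ is chordal SLE$_2$ in $D$ parametrized by Minkowski content, and $\Theta$ is its total content. Processes are given the topology of locally uniform convergence.

\begin{theorem}\label{thm:main}
For every local observable $f$ there are constants $c(f)\in\mathbb R$ and $\sigma(f)\ge0$, not depending on the domain, with the following property. Put
\[
S_j=\sum_{i=0}^{j\wedge T}\big[f(\eta,\eta_i)-c(f)\big].
\]
Then, jointly in law,
\[
\big(\gamma_n(t),\ N^{-1/2}S_{\lfloor Nt\rfloor}\big)_{t\ge0}\longrightarrow
\big(\gamma(t\wedge\Theta),\ \sigma(f)\,W(t\wedge\Theta)\big)_{t\ge0},
\]
where $W$ is a standard Brownian motion independent of $\gamma$. Jointly with this, for every Lipschitz function $\varphi$,
\begin{equation}\label{eq:field}
N^{-1/2}\sum_{x\in\eta}\varphi(x/n)\big[f(\eta,x)-c(f)\big]\longrightarrow\sigma(f)\int_0^\Theta\varphi(\gamma(t))\,dW(t).
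\end{equation}
\end{theorem}

Given $\gamma$, the right side of \eqref{eq:field} is Gaussian white noise with intensity $\sigma(f)^2$ times Minkowski content. Proposition~\ref{prop:var} below characterizes when $\sigma(f)>0$, and this holds for all the examples above. Orientation has to be excluded. The sum of the oriented steps is the displacement, which fluctuates on the larger scale $n$.

The exponent $5/4$ is due to Kenyon \cite{Ken}, who introduced a branch cut into the problem. Lawler \cite{La1} used signed weights to estimate the edge probability up to constants, and \cite{BLV} made that argument sharp. Lawler \cite{La2} later showed that LERW conditioned to visit a point converges locally to a two-sided walk, with a power rate whose exponent is not specified. Kenyon and Wilson \cite{KW} computed local probabilities of this limit. For instance, their results give $c(f)=2-\sqrt2$ for the number of turns.

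These papers identify $c(f)$, but their error terms do not reach the scale of the fluctuations. There are of order $n^2$ sites, so just to center the sum one needs an error $o(n^{-11/8})$ in a one-point function of size $n^{-3/4}$. We obtain the exponent $7/4$. To our knowledge, Theorem~\ref{thm:main} is the first central limit theorem for local statistics along a lattice path converging to SLE.

We do not compute $\sigma(f)$ in closed form. Nor do we prove the stronger universality statement that LERW reweighted by $\exp\{\beta\sum f\}$, with $\beta$ fixed and the fugacity adjusted, still converges to SLE$_2$.

The proof starts from the determinantal identity of \cite{BLV}. We expand it one order further, uniformly over strands of all sizes, and sum over strands. The resulting estimate holds in every simply connected domain, so it can be used in the slit domains created by the path. This gives a martingale approximation in the manner of Maxwell and Woodroofe \cite{MW} and Peligrad and Utev \cite{PU}. Independence of the noise comes from the fact that LERW can be explored from both ends.

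\subsection{Notation and set-up}\label{sec:notation}

We work in $\Z^2=\Z+i\Z$ without rescaling.
\begin{itemize}
\item Distances in $\Z^2$ are taken in the maximum norm $|\cdot|$. We write $B(x,r)=\{z\in\Z^2:|z-x|\le r\}$ and $B_r=B(0,r)$. Radii are rounded down when necessary.

\item A finite set $A\subset\Z^2$ is \emph{simply connected} if it and its complement are connected. A boundary edge $a\in\partial_eA$ has endpoints $a_-\in A$ and $a_+\notin A$. A \emph{triple} $(A,a,b)$ is such a set together with two distinct boundary edges. We put $r_A(x)=\dist(x,\Z^2\setminus A)$.

\item A walk $\omega$ has mass $p(\omega)=4^{-|\omega|}$. We write $h_a(z)$ for the probability that random walk from $z$ leaves $A$ through $a$. We write $H_A(a,b)$ for the mass of the walks that enter $A$ through $a$ and first leave it through $b$.

\item LERW in $(A,a,b)$ is the loop-erasure $\eta=[\eta_0,\ldots,\eta_T]$ of the part in $A$ of such a walk, so $\eta_0=a_-$ and $\eta_T=b_-$. Its filtration is $(\F_j)$, and $\E_j=\E[\,\cdot\mid\F_j]$. All processes are extended to $j\in\Z$ by freezing them before time $0$ and after time $T$.

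\item We fix a local observable $f$ of range $k\ge1$. Constants $c,C$ may depend on $f$ and on the constant $C_0$ below.

\item A sequence of triples $(A_n,a_n,b_n)$ and numbers $N=N_n$ is \emph{regular} if for some $C_0$ and all large $n$,
\[
\diam A_n\le C_0n,\qquad H_{A_n}(a_n,b_n)\ge n^{-C_0},\qquad n^{5/4}+\E T\le C_0N.
\]
\end{itemize}

We prove a lattice statement that needs no smoothness of the boundary. Let $\varepsilon_1,\varepsilon_2,\ldots$ be fair signs, independent of each other and of $\eta$. We use them to continue the sum past time $T$:
\[
Y_n(t)=N^{-1/2}\Big[S_{\lfloor Nt\rfloor}+\sigma(f)\sum_{T<i\le Nt}\varepsilon_i\Big].
\]

\begin{theorem}\label{thm:discrete}
There are constants $c(f)$ and $\sigma=\sigma(f)$ such that the following hold for every regular sequence.
\begin{enumerate}
\item[(i)] $\Var S_T=\sigma^2\,\E T+o(N)$.
\item[(ii)] $Y_n$ converges in law to $\sigma W$.
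\item[(iii)] If $U_n\subset\Z^2$ and $\liminf\Prob(\eta\cap U_n\ne\emptyset)>0$, then {\rm(ii)} also holds conditionally on $\eta\cap U_n\neq\emptyset$.
\end{enumerate}
\end{theorem}

Write $X_x(\eta)=[f(\eta,x)-c(f)]\,1\{x\in\eta\}$. A \emph{detour} is a bi-infinite self-avoiding walk $\zeta$ that agrees with the axis $\Z$ outside a finite set. Its \emph{excess} is the finite sum $\sum_x[X_x(\zeta)-X_x(\Z)]$.

\begin{proposition}\label{prop:var}
We have $\sigma(f)=0$ if and only if every detour has zero excess.
\end{proposition}
\begin{proof} See Section~\ref{sec:var}. \end{proof}

Rectangular bumps settle the examples. For turns, bumps of heights $1$ and $2$ have excesses $4-2c(f)$ and $4-4c(f)$, which cannot both vanish. For self-contacts, and for the size of the $R$-neighborhood with $R\ge1$, compare a narrow and a wide bump of the same large height. The size of the neighborhood is a sum of a local observable: share each of its points equally among the vertices of $\eta$ within distance $R$.

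\subsection{Outline of proof}

There are three estimates. The first defines $c(f)$.

\begin{theorem}\label{thm:onepoint}
There is a constant $c(f)$ such that for every triple and every $x\in A$, with $r=r_A(x)$,
\[
\Prob(x\in\eta)\le Cr^{-3/4},\qquad |\E X_x|\le Cr^{-7/4}\log(2r).
\]
\end{theorem}
\begin{proof} See Section~\ref{sec:onepoint}. \end{proof}

Consider the martingale $M_j=\E_jS_T$. The difference $M_j-S_j$ is a sum over sites. We measure the part of it that comes from sites near the tip by
\[
R_j(\rho)=\sum_{x\in B(\eta_j,\rho)}\big|\E_jX_x-X_x1\{x\in\eta[0,j]\}\big|.
\]

\begin{theorem}\label{thm:drift}
For a regular sequence and all large $n$,
\begin{align}
\E\sup_j|M_j-S_j|^2&\le Cn^{2/3}\log^2n,\label{eq:a}\\
\sum_{j\ge-\rho}\E R_j(\rho)^2&\le C\rho^{4/5}N\qquad(1\le\rho\le n^{9/8}).\label{eq:b}
\end{align}
Moreover, for every $U\subset\Z^2$, every $j\ge0$ and every $\F_j$-measurable $\Psi$ with $|\Psi|\le1$,
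\begin{equation}\label{eq:c}
\big|\E[\Psi\,(M_T-M_j);\ \eta\cap U\ne\emptyset]\big|\le Cn^{1/3}\log n.
\end{equation}
\end{theorem}
\begin{proof} See Section~\ref{sec:contacts}. \end{proof}

Let $\xi_j=M_j-M_{j-1}$ and $V_J=\sum_{j\le J}\xi_j^2$.

\begin{theorem}\label{thm:qv}
There is $\sigma=\sigma(f)\ge0$ such that for every regular sequence,
\[
\E\sup_{J\ge0}\big|V_J-\sigma^2(J\wedge T)\big|=o(N).
\]
\end{theorem}
\begin{proof} See Section~\ref{sec:qv}. \end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete} assuming Theorems~\ref{thm:drift} and~\ref{thm:qv}]
Part (i) follows from $\Var S_T=\E V_T$.

By \eqref{eq:a} we may replace $S$ by $M-M_0$ in the definition of $Y_n$. This makes $Y_n$ a martingale. Its largest jump tends to zero in $L^2$ by \eqref{eq:a}, and its quadratic variation tends to $\sigma^2t$ in $L^1$. The martingale central limit theorem \cite[Theorem 7.1.4]{EK} gives (ii).

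For (iii), the conditional laws have bounded densities with respect to the unconditioned ones. So they are tight, and every limit is absolutely continuous with respect to the law of $\sigma W$. In particular the limit has quadratic variation $\sigma^2t$. Apply \eqref{eq:c} at the times $\lfloor Ns\rfloor$ and $\lfloor Nt\rfloor$, where $s<t$, and subtract. Since the signs are independent of $\eta$, this gives
\[
\E\big[\Psi(Y_n|_{[0,s]})\,(Y_n(t)-Y_n(s))\mid\eta\cap U_n\ne\emptyset\big]\longrightarrow0
\]
for every bounded continuous $\Psi$. The variables $Y_n(t)$ are bounded in $L^2$, so the limit is a martingale. L\'evy's characterization identifies it as $\sigma W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\partial D$ is analytic, at most $Cnr$ vertices of $A_n$ lie within distance $r$ of its complement. Theorem~\ref{thm:onepoint} therefore gives $\E T\le Cn^{5/4}$. A Harnack chain of length $O(\log n)$ gives $H_{A_n}(a_n,b_n)\ge n^{-C}$. So the sequence is regular.

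Let $(\gamma,Y)$ be a subsequential limit of $(\gamma_n,Y_n)$. Take a compact set $E\subset\mathbb C$ and a number $\delta>0$ that is not an atom of the law of $\dist(\gamma,E)$. Part (iii) with $U_n=\{z:\dist(z/n,E)\le\delta\}$ shows that $Y$ is independent of the event $\{\dist(\gamma,E)\le\delta\}$. Letting $\delta\downarrow0$, we see that $Y$ is independent of $\{\gamma\cap E=\emptyset\}$. These events are closed under intersection and generate the $\sigma$-algebra of the trace. The trace determines the simple curve $\gamma$ with its natural parametrization. Hence $Y$ is independent of $\gamma$, and stopping at $T/N$ gives the first assertion.

For \eqref{eq:field}, summation by parts shows that $\sum_j\varphi(\eta_j/n)X_{\eta_j}$ differs from $\sum_j\varphi(\eta_{j-1}/n)\xi_j$ by at most
\[
C(1+T/n)\big(1+\sup_j|M_j-S_j|\big).
\]
In probability this is $O(n^{7/12}\log n)=o(N^{1/2})$. Now freeze $\varphi(\gamma_n(t))$ on time intervals of length $\delta$, and let $\omega_{n,\delta}$ be the largest change this causes. By the Davis and Cauchy--Schwarz inequalities, the martingale sum changes by at most $CN^{1/2}\|\omega_{n,\delta}\|_2$ in $L^1$. Let $n\to\infty$ and then $\delta\to0$.
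\end{proof}

\section{Preliminaries}

\subsection{Random walk estimates}

We use the discrete Harnack inequality, the interior gradient estimate and the Beurling estimate; see \cite[Chapter 6]{LL}. Let $s\ge1$, and let $O$ be either an unbounded connected set meeting $B_s$ or one of the half-diagonals
\[
I_+=\{j(1+i):j\ge1\},\qquad I_-=\{j(1+i):j\le0\}.
\]
The Beurling estimate and its time reversal say that, for $R\ge s$,
\begin{equation}\label{eq:beurling}
\begin{aligned}
\Prob^z(\text{reach }\{|y|=R\}\text{ before }O)&\le C(s/R)^{1/2},&&|z|\le s,\\
\Prob^z(\text{reach }B_s\text{ before }O)&\le C(s/R)^{1/2},&&|z|\ge R.
\end{aligned}
\end{equation}

We also need that for every triple with $r=r_A(0)\ge4$,
\begin{equation}\label{eq:Hlower}
H_A(a,b)\ge c\,h_a(0)h_b(0).
\end{equation}
To see this, let $\mu$ be the mass of walks from $a$ stopped on reaching $B_{r/2}$. The Green's function $G_A(z,0)$ is bounded for $|z|=r/2$, because the complement of $A$ is connected and comes within distance $r$ of $0$. Hence $h_a(0)\le C\mu$. By Harnack's inequality, $H_A(a,b)\ge c\mu h_b(0)$.

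\subsection{Loop-erased random walk}\label{sec:lerw}

Let $m$ be the random walk loop measure. Let $F(\zeta;A)$ be the exponential of the $m$-mass of the loops in $A$ that meet $\zeta$. The walks in $A$ with loop-erasure $\eta$ have total mass
\[
\hat p(\eta)=p(\eta)F(\eta;A);
\]
see \cite[Chapter 9]{LL}. We include the boundary edges that $\eta$ uses in $p(\eta)$, so LERW has law $\hat p/H_A(a,b)$.

This formula gives reversibility and the \emph{two-sided Markov property}. Condition on $\eta$ beginning with $\zeta$ and ending with $\zeta'$, either of which may be empty. Condition also on the edges $a',b'$ that attach the rest of $\eta$ to them. The rest is then LERW in $(A',a',b')$, where $A'$ is the component of $A\setminus(\zeta\cup\zeta')$ containing it. This component is simply connected.

One case will be used often. Suppose $B=B(x,\rho)\subset A$. On the event that $\eta$ meets $B$, condition on the path up to the first edge entering $B$ and from the last edge leaving $B$. We call this \emph{conditioning on the ends outside $B$}. The middle is LERW in a triple with $B\subset A'$ and $a',b'\in\partial_eB$. A Harnack chain in $B$ gives
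\begin{equation}\label{eq:Hball}
H_{A'}(a',b')\ge H_B(a',b')\ge c\rho^{-C}.
\end{equation}

\subsection{Signed weights}

Let $w=(1+i)/2$. Put $Q(e)=-1$ if the edge $e$ crosses the half-line $w+[0,\infty)$, and $Q(e)=1$ otherwise. Extend $Q$ multiplicatively to walks and set $q=pQ$. A superscript $q$ means that $p$ has been replaced by $q$. Let $\Gamma_A$ be the exponential of twice the $m$-mass of the loops in $A$ with odd winding number about $w$.

We use two results of \cite{BLV}. By its Theorem 1.4 and Koebe's theorem,
\begin{equation}\label{eq:Gamma}
\Gamma_A\asymp r_A(0)^{1/4}
\end{equation}
for simply connected $A\ni0$. By its Theorem 1.2, if $A=B_n$ and $a,b$ are the two boundary edges on the real axis, then for large $n$
\begin{equation}\label{eq:lower}
\Prob(x\in\eta)\ge cn^{-3/4},\qquad x\in B_{n/2}.
\end{equation}
We call these triples \emph{the squares}.

Let $\lambda\subset B_s$ be a self-avoiding walk with endpoints $y_1,y_2$ that has $0$ as an inner vertex, and let $A\supset B_{s+1}$. Write $Z_A(a,b;\lambda)$ for the $\hat p$-mass of the paths from $a$ to $b$ that traverse $\lambda$ in either direction. Write $\psi_A(y_i,a)$ for the $q$-mass of the walks from $y_i$ that leave $A$ through $a$ without returning to $\lambda$. Set
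\[
\Delta_A(a,b)=\psi_A(y_1,a)\psi_A(y_2,b)-\psi_A(y_1,b)\psi_A(y_2,a).
\]
The next lemma is \cite[Theorem 3.1]{BLV}, with the sign recorded and with no particular edge prescribed at $0$.

\begin{lemma}\label{lem:identity}
There are signs $\epsilon(A,a,b)$ and $\epsilon(\lambda)$, depending only on their arguments, such that
\[
Z_A(a,b;\lambda)=\epsilon(A,a,b)\,\epsilon(\lambda)\,p(\lambda)\,\Gamma_A\,F^q(\lambda;A)\,\Delta_A(a,b).
\]
\end{lemma}

\begin{proof}
Suppose $0\in\eta$. A loop in $A$ that avoids $\eta$ cannot separate $w$ from infinity, so it has winding number zero. Thus $F(\eta;A)=\Gamma_AF^q(\eta;A)$.

For two paths $\eta,\eta'$ from $a$ to $b$, we have $Q(\eta)Q(\eta')=-1$ exactly when the closed walk they form winds an odd number of times about $w$. Since $A$ is simply connected, this happens exactly when $w$ is to the left of one path and to the right of the other. If $\eta$ traverses $\lambda$, the side of $w$ is determined by the two oriented edges at $0$, and it changes when $\lambda$ is reversed.

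So, up to a sign of the stated form, $Z_A/\Gamma_A$ is the sum of $q(\eta)F^q(\eta;A)$ over the paths traversing $\lambda$ in one direction, minus the same sum for the other direction. Fomin's identity \cite{Fom}, which is algebraic and so applies to $q$, evaluates this difference as $q(\lambda)F^q(\lambda;A)\Delta_A(a,b)$.
\end{proof}

\section{The one-point estimate: proof of Theorem~\ref{thm:onepoint}}\label{sec:onepoint}

By translation we take $x=0$.

\subsection{Spinors near the branch point}

A function $u$ is \emph{$q$-harmonic} at $z$ if $u(z)=\sum_{y\sim z}q([z,y])u(y)$. Equivalently, $u$ is harmonic on the double cover of $\Z^2$ branched at $w$ and has opposite values on the two sheets. Its absolute value is subharmonic.

We use the reduction to a slit plane from \cite{CHI,KW}. Reflection in the diagonal preserves $|z|$. It lifts to an involution of the cover that fixes the vertices over $I_-$ and exchanges the two vertices over each point of $I_+$. Split $u=u_++u_-$ into its even and odd parts. Then $u_\pm$ vanishes on $I_\pm$. The cover is trivial over $\Z^2\setminus I_\pm$, and there $u_\pm$ is an ordinary harmonic function that is symmetric in the diagonal. Conversely, every such symmetric function defines a function that is $q$-harmonic on $I_\pm$ as well.

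Applying \eqref{eq:beurling} to $u_\pm$ gives the following.

\begin{lemma}\label{lem:growth}
If $u$ is $q$-harmonic on $\{|z|<R\}$, then
\[
|u(z)|\le C\Big(\frac{1+|z|}R\Big)^{1/2}\max_{|y|=R}|u(y)|.
\]
If $u$ is $q$-harmonic on $\{s<|z|<R\}$, where $s\ge1$, then on that set
\[
|u(z)|\le C\Big(\frac s{|z|}\Big)^{1/2}\max_{|y|=s}|u(y)|+C\Big(\frac{|z|}R\Big)^{1/2}\max_{|y|=R}|u(y)|.
\]
\end{lemma}

The gap between the exponents $1/2$ and $3/2$ in the next lemma produces the gap between $3/4$ and $7/4$.

\begin{lemma}\label{lem:expansion}
There are functions $P_1,P_2$, $q$-harmonic on $\Z^2$, with $|P_i(z)|\le C(1+|z|)^{1/2}$ and the following property. Suppose $u$ is $q$-harmonic on $\{|z|<R\}$ and $|u|\le1$ on $B_R$. Put $\alpha_1=u(0)$ and $\alpha_2=u(1+i)$. Then $|\alpha_i|\le CR^{-1/2}$, and on $B_R$,
\[
|u(z)-\alpha_1P_1(z)-\alpha_2P_2(z)|\le C\Big(\frac{1+|z|}R\Big)^{3/2}.
\]
\end{lemma}

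\begin{proof}
Let $e_R(z)$ be the probability of leaving $B_R$ before hitting $I_+$. The probability that a walk from $0$ first hits $I_+$ at $j(1+i)$ is the coefficient of $t^j$ in $1-\sqrt{1-t}$; see \cite[Section 3.1]{KW}. Hence $e_R(0)\ge cR^{-1/2}$. By \eqref{eq:beurling}, a subsequential limit of $e_R/e_R(0)$ defines $P_1$. It has the required growth, $P_1(0)=1$ and $P_1(1+i)=0$. The symmetry $z\mapsto1+i-z$ gives $P_2$, with $P_2(0)=0$ and $P_2(1+i)=1$.

The bound on $\alpha_i$ is Lemma~\ref{lem:growth}. Subtracting $\alpha_1P_1+\alpha_2P_2$, we may assume that $u(0)=u(1+i)=0$ and $|u|\le C$. We may also assume that $R$ is large.

We first show that $u=O(R^{-3/2})$ on each fixed bounded set. Regard $v=u_+$ as a symmetric harmonic function off $I_+$, and put
\[
v'(z)=v(z)-v(z-1-i).
\]
This function is harmonic off $I_+$. It vanishes on all of $I_+$, including the tip, because $v(0)=0$. The gradient estimate on the cover gives $|v'|\le C/R$ at $|z|=R/2$. So $v'=O(R^{-3/2})$ on bounded sets, by \eqref{eq:beurling}.

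Thus, on bounded sets and up to $O(R^{-3/2})$, the function $v$ equals a constant $v_d$ on each line $\operatorname{Re}z-\operatorname{Im}z=d$. We have $v_0=0$ and $v_1=v_{-1}$. Harmonicity gives $v_{d-1}+v_{d+1}=2v_d+O(R^{-3/2})$ for every $d$; for $d=0$ use the vertex $0$. By induction each $v_d$ is $O(R^{-3/2})$. The same argument applies to $u_-$.

Finally, the difference of $u$ in a coordinate direction, taken on the cover, is $q$-harmonic on $\{3<|z|<R/2\}$. It is $O(R^{-3/2})$ at $|z|=3$ and $O(R^{-1})$ at $|z|=R/2$. By Lemma~\ref{lem:growth} it is $O(R^{-3/2}|z|^{1/2})$. Summing along a lattice path proves the claim for $|z|\le R/2$, and for larger $|z|$ it is trivial.
\end{proof}

\subsection{Removing a strand}

Let $\lambda\subset B_s$. For a function $\phi$, let $\Ext_A\phi$ equal $\phi$ on $\lambda$, vanish off $A$, and be $q$-harmonic on $A\setminus\lambda$. It is bounded by $\|\phi\|_\lambda=\max_\lambda|\phi|$.

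\begin{lemma}\label{lem:far}
There is an absolute integer $L\ge2$ such that the following hold whenever $B_\rho\subset A$. If $\rho\ge Ls$, then
\begin{equation}\label{eq:Ffar}
\big|\log F^q(\lambda;A)-\log F^q(\lambda;B_\rho)\big|\le Cs/\rho.
\end{equation}
If $\rho\ge2Ls$, then
\begin{equation}\label{eq:Efar}
|\Ext_A\phi-\Ext_{B_\rho}\phi|\le C(s/\rho)\|\phi\|_\lambda\quad\text{on }B_{Ls+1}.
\end{equation}
\end{lemma}

\begin{proof}
For $t\ge s$ let $\beta(t)=\sup_{|z|\ge t}|\Ext_A\phi(z)|$. By the maximum principle it is attained at $|z|=t$. For $s<t<\rho$, Lemma~\ref{lem:growth} gives
\[
\beta(\rho)\le\beta(t)\le C(s/t)^{1/2}\|\phi\|_\lambda+C(t/\rho)^{1/2}\beta(\rho).
\]
Taking $t$ to be a small fixed multiple of $\rho$, we get
\begin{equation}\label{eq:decay}
\beta(\rho)\le C(s/\rho)^{1/2}\|\phi\|_\lambda.
\end{equation}
This bound is trivial when $\rho/s$ is bounded, so it holds for all $\rho\ge s$.

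Let $u$ be $q$-harmonic on $B_\rho$ and equal to $\Ext_A\phi$ outside. By \eqref{eq:decay} and Lemma~\ref{lem:growth}, $|u|\le C(s/\rho)\|\phi\|_\lambda$ on $B_{Ls+1}$. On $B_\rho$ we have $\Ext_A\phi-\Ext_{B_\rho}\phi=u-\Ext_{B_\rho}u$. This proves \eqref{eq:Efar}.

For vertices $z,z'$ on the outer boundary of $B_\rho$, consider the walks that start at $z$, stay in $A$ until they hit $\lambda$, and then first leave $B_\rho$ at $z'$. Let $\mathsf T(z,z')$ be their $q$-mass. Then $\mathsf T(\cdot,z')=\Ext_A\phi$, where $\phi$ is the $q$-mass of the walks that first leave $B_\rho$ at $z'$. We have $|\phi|\le C/\rho$ on $B_{\rho/2}$, so $\|\phi\|_\lambda\le C\rho^{-1}(s/\rho)^{1/2}$ by Lemma~\ref{lem:growth}. With \eqref{eq:decay} this gives $|\mathsf T(z,z')|\le Cs/\rho^2$. Therefore $|\operatorname{tr}\mathsf T^j|\le(C_1s/\rho)^j$ for an absolute constant $C_1$.

The difference in \eqref{eq:Ffar} is the signed mass of the loops in $A$ that meet $\lambda$ and leave $B_\rho$. Sorting these loops by the number of round trips they make, it equals $\sum_{j\ge1}j^{-1}\operatorname{tr}\mathsf T^j$. Take $L\ge2C_1$.
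\end{proof}

In particular $F^q(\lambda;B_\rho)$ has a limit $F^q(\lambda)$ as $\rho\to\infty$, and $\Ext_{B_\rho}\phi$ has a limit $\Ext\phi$ on $B_{Ls+1}$.

\subsection{Expanding the determinant}

Let $\mathcal L_s$ be the set of unoriented self-avoiding walks through $0$ whose endpoints have norm $s$ and whose other vertices have smaller norm. A path through $0$ that starts and ends outside $B_s$ contains exactly one of them, its \emph{strand at scale $s$}. For $\lambda\in\mathcal L_s$ put
\[
\nu(\lambda)=\sum_{e\ne e'\in\partial_eB_{Ls}}Z_{B_{Ls}}(e,e';\lambda).
\]
The error in the next result is proportional to $\nu(\lambda)$, which is itself a LERW mass. This is what lets us sum over strands.

\begin{proposition}\label{prop:strand}
There are numbers $\pi(\lambda)$ and $\G_A(a,b)$ with
\[
|\pi(\lambda)|\le Cs^{3/4}\nu(\lambda),\qquad|\G_A(a,b)|\le Cr^{-3/4}h_a(0)h_b(0),
\]
such that for $\lambda\in\mathcal L_s$ and $r=r_A(0)\ge4Ls$,
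\[
\big|Z_A(a,b;\lambda)-\pi(\lambda)\G_A(a,b)\big|\le C(s/r)^{7/4}\,\nu(\lambda)\,h_a(0)h_b(0).
\]
\end{proposition}

\begin{proof}
Write $B=B_{Ls}$. The $q$-mass of the walks from $z$ that leave $A$ through $a$ without meeting $\lambda$ is $g_a(z)$, where $g_a=h_a^q-\Ext_Ah^q_a$. Decomposing the walks in $\psi_A$ at their first exit from $B$ gives
\begin{equation}\label{eq:CB}
\Delta_A(a,b)=\sum_{e,e'\in\partial_eB}\Delta_B(e,e')\,g_a(e_+)\,g_b(e'_+).
\end{equation}
Lemma~\ref{lem:identity} in $B$, together with \eqref{eq:Gamma} and \eqref{eq:Ffar}, gives
\begin{equation}\label{eq:norm}
p(\lambda)F^q(\lambda)\sum_{e,e'}|\Delta_B(e,e')|\le Cs^{-1/4}\nu(\lambda).
\end{equation}

By Harnack's inequality, $|h_a^q|\le h_a\le Ch_a(0)$ on $B_{r/2}$. Let $\alpha_1,\alpha_2$ be the coefficients of $h_a^q$ in Lemma~\ref{lem:expansion}, and let $\beta_1,\beta_2$ be those of $h_b^q$. They do not depend on $\lambda$. Put $P_i^\lambda=P_i-\Ext P_i$. This does not depend on $A$, and it is $O(s^{1/2})$ on $B_{Ls+1}$. By Lemma~\ref{lem:expansion} and \eqref{eq:Efar}, on $B_{Ls+1}$,
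\[
g_a=\alpha_1P_1^\lambda+\alpha_2P_2^\lambda+O\big((s/r)^{3/2}h_a(0)\big),
\]
and the main term is $O((s/r)^{1/2}h_a(0))$. The same holds for $g_b$.

Insert these expansions in \eqref{eq:CB}. Since $\Delta_B$ is antisymmetric,
\[
\Delta_A(a,b)=(\alpha_1\beta_2-\alpha_2\beta_1)\,\delta(\lambda)+O\Big((s/r)^2h_a(0)h_b(0)\sum_{e,e'}|\Delta_B(e,e')|\Big),
\]
where $\delta(\lambda)=\sum_{e,e'}\Delta_B(e,e')P_1^\lambda(e_+)P_2^\lambda(e'_+)$. Define
\[
\pi(\lambda)=\epsilon(\lambda)p(\lambda)F^q(\lambda)\delta(\lambda),\qquad
\G_A(a,b)=\epsilon(A,a,b)\,\Gamma_A\,(\alpha_1\beta_2-\alpha_2\beta_1).
\]
Their bounds follow from \eqref{eq:norm} and \eqref{eq:Gamma}. Now use Lemma~\ref{lem:identity} in $A$, together with $F^q(\lambda;A)=F^q(\lambda)[1+O(s/r)]$. The total error is at most
\[
C\,r^{1/4}\cdot s^{-1/4}\nu(\lambda)\cdot(s/r)^2\,h_a(0)h_b(0).\qedhere
\]
\end{proof}

\subsection{Summing over strands}

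\begin{proof}[Proof of Theorem~\ref{thm:onepoint}]
We may assume that $r$ is large. Proposition~\ref{prop:strand} with $s=1$ gives
\begin{equation}\label{eq:upper}
\hat p(0\in\eta)\le Cr^{-3/4}h_a(0)h_b(0).
\end{equation}
With \eqref{eq:Hlower} this is the first assertion.

Let $\mathcal R_s$ be the event that $\eta$ visits $B_k$, then reaches norm $s$, and then visits $B_k$ again. Condition on the ends outside $B_k$. The middle is the loop-erasure of an excursion whose total mass is bounded below, by \eqref{eq:Hball}. On $\mathcal R_s$ this excursion reaches norm $s$ and returns to $B_k$ without leaving $A'$. By \eqref{eq:beurling} this has mass at most $C/s$. Applying \eqref{eq:upper} at the points of $B_k$, we obtain
\begin{equation}\label{eq:return}
\hat p(\mathcal R_s)\le Cs^{-1}r^{-3/4}h_a(0)h_b(0).
\end{equation}

Fix a large power of two $s_0>2k$, and let $s$ run over $s_0,2s_0,4s_0,\ldots$. For $\lambda\in\mathcal L_{s_0}$ put $d(\lambda)=f(\lambda,0)$. For $\lambda\in\mathcal L_s$ with $s>s_0$ put $d(\lambda)=f(\lambda,0)-f(\lambda',0)$, where $\lambda'$ is the strand of $\lambda$ at scale $s/2$. In the second case, if $d(\lambda)\ne0$ then every path containing $\lambda$ belongs to $\mathcal R_{s/2}$. Apply \eqref{eq:return} in $B_{Ls}$ and sum over both boundary edges, using $\sum_eh_e(0)=1$. This gives
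\begin{equation}\label{eq:sumnu}
\sum_{\lambda\in\mathcal L_s}|d(\lambda)|\,\nu(\lambda)\le Cs^{-7/4}.
\end{equation}
Hence the series $\pi(f)=\sum_s\sum_{\lambda\in\mathcal L_s}d(\lambda)\pi(\lambda)$ converges, and its terms of scale $s$ contribute $O(1/s)$.

Let $s_1$ be the largest scale with $4Ls_1\le r$. If $0\in\eta$ and $\mathcal R_{s_1}$ does not occur, then $f(\eta,0)$ is the sum of $d$ over the strands of $\eta$ at scales $s_0,\ldots,s_1$. By Proposition~\ref{prop:strand} and \eqref{eq:sumnu}, each of these $O(\log r)$ scales contributes an error $O(r^{-7/4}h_a(0)h_b(0))$. The event $\mathcal R_{s_1}$ and the tail of the series contribute errors of the same order. Dividing by $H_A(a,b)$ and using \eqref{eq:Hlower}, we find
\[
\E[f(\eta,0);\,0\in\eta]=\pi(f)\,\frac{\G_A(a,b)}{H_A(a,b)}+O(r^{-7/4}\log r).
\]
This also holds for the constant observable $1$. By \eqref{eq:lower}, its coefficient $\pi(1)$ is not zero. Set $c(f)=\pi(f)/\pi(1)$.
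\end{proof}

\section{Counting contacts: proof of Theorem~\ref{thm:drift}}\label{sec:contacts}

Suppose $B(x,\rho)\subset A$ and $\rho\ge k$. Conditioning on the ends outside this ball and applying Theorem~\ref{thm:onepoint} gives
\begin{equation}\label{eq:ball}
|\E X_x|\le C\rho^{-5/3}\,\Prob\big(\eta\cap B(x,\rho)\ne\emptyset\big).
\end{equation}
We have weakened the exponent to remove the logarithm. To sum \eqref{eq:ball} in a slit domain, we must know how often the future of the path comes near its past.

For sets $E,O\subset\Z^2$ and a power of two $r$, consider the points of $E$ within distance $2r$ of $O$. Let $K_r(E,O)$ be the largest number of such points that are at mutual distances at least $r$. Put $K(E,O)=\max_rK_r(E,O)$. With $O_j=(\Z^2\setminus A)\cup\eta[0,j]$, define
\[
K_j=K(\eta[j,T],O_j),\qquad K_j^\rho=K\big(\eta[j,T]\cap B(\eta_j,2\rho),O_j\big),\qquad K^*=\max_jK_j.
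\]

\begin{lemma}\label{lem:contacts}
For every triple, every $x\in A$, every $r$ and every $t\ge0$,
\[
\Prob\big(\eta_j=x\text{ and }K_r(\eta[j,T],O_j)\ge t\text{ for some }j\big)\le\frac{Ce^{-ct}}{H_A(a,b)}.
\]
\end{lemma}

\begin{proof}
Fix $\eta[0,j]=\zeta$. The set $O_j$ is connected and unbounded. So a walk within distance $2r$ of it hits it before moving a distance $Cr$, with probability at least $1/2$. Each such attempt accounts for a bounded number of $r$-separated points. The walks from $x$ that avoid $O_j$ until they exit through $b$, and whose range has $K_r\ge t$, therefore have mass at most $Ce^{-ct}$.

The future of $\eta$ lies in the range of such a walk. Multiply by $\hat p(\zeta)$ and sum over $\zeta$. The sum of $\hat p(\zeta)$ is the mass of all walks in $A$ from $a$ to $x$, which is $h_a(x)\le1$.
\end{proof}

For a regular sequence, a union bound over $x$ and $r$ gives
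\begin{equation}\label{eq:Kstar}
\Prob(K^*\ge t)\le n^Ce^{-ct}.
\end{equation}

\begin{lemma}\label{lem:R}
For $\rho\ge k$ we have $R_j(\rho)\le C\rho^{1/3}\big(K_j^\rho+\E_jK_j^\rho\big)1\{j<T\}$.
\end{lemma}

\begin{proof}
The left side vanishes when $j\ge T$. Suppose $j<T$. Let $x\in B(\eta_j,\rho)$ and $d=\dist(x,O_j)$, so that $d\le\rho$.

If $d>2k$, the Markov property and \eqref{eq:ball} bound the term of $R_j(\rho)$ at $x$ by
\[
Cd^{-5/3}\,\Prob\big(\dist(x,\eta[j,T])\le d/2\mid\F_j\big).
\]
Among the points $x$ with $r/2<d\le r$, the event in this display holds for at most $Cr^2K_j^\rho$. Summing $r^{1/3}$ over the powers of two $r\le2\rho$ gives $C\rho^{1/3}\E_jK_j^\rho$.

If $d\le2k$, let $E_x$ be the event that $\eta[j,T]$ meets $B(x,k)$. Off $E_x$, both $X_x$ and $X_x1\{x\in\eta[0,j]\}$ equal the $\F_j$-measurable variable $X_x(\eta[0,j])$. So the term at $x$ is at most $C(1_{E_x}+\E_j1_{E_x})$. At most $CK_j^\rho$ of these events occur.
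\end{proof}

\begin{proof}[Proof of \eqref{eq:a}]
Taking $\rho=C_0n$ in Lemma~\ref{lem:R} gives $|M_j-S_j|\le Cn^{1/3}(K^*+\E_jK^*)$. Apply Doob's inequality and \eqref{eq:Kstar}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:b}]
We may assume $\rho\ge k$. The negative times contribute at most $C\rho^{5/3}\log^2n$, which is at most $C\rho^{4/5}N$ for $\rho\le n^{9/8}$. By Lemma~\ref{lem:R} and Jensen's inequality, it remains to prove
\begin{equation}\label{eq:Ksum}
\E\sum_{0\le j<T}(K_j^\rho)^2\le C\rho^{1/10}N.
\end{equation}
Since $T\le Cn^2$, the bound \eqref{eq:Kstar} shows that the left side is at most $CN\log^2n$. This settles the case $\rho\ge\log^{20}n$.

Let $\rho<\log^{20}n$. At most $C\rho^2K^*$ vertices of $\eta$ lie within distance $2\rho$ of $\Z^2\setminus A$. They contribute at most $C\rho^2\E(K^*)^3$, which is $O(N)$.

For any other vertex $x$, condition on the ends outside $B=B(x,2\rho)$. If $\eta_j=x$, then $\eta[j,T]\cap B$ belongs to the middle, and passing from $A$ to $A'$ only enlarges $O_j$. Apply Lemma~\ref{lem:contacts} to the middle, with \eqref{eq:Hball} and a union bound over $r\le8\rho$. This gives
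\[
\Prob(\eta_j=x\text{ and }K_j^\rho\ge t\text{ for some }j)\le C\rho^Ce^{-ct}\,\Prob(\eta\cap B\ne\emptyset).
\]
The sum over $x$ of $\Prob(\eta\cap B(x,2\rho)\neq\emptyset)$ is at most $C\rho^2\,\E(T+1)$. So the expected number of these vertices with $K^\rho_j\ge t$ is at most $CN\min(1,\rho^Ce^{-ct})$. Their contribution to \eqref{eq:Ksum} is at most $CN\log^2(2\rho)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:c}]
Let $\tilde K^*$ be $K^*$ for the reversed path. It also satisfies \eqref{eq:Kstar}.

Condition on $\eta$ beginning with $\zeta$ and ending with $\zeta'$. Let $\Sigma$ be the sum of $X_x$ over the vertices in between. The argument of Lemma~\ref{lem:R} applies with $O=(\Z^2\setminus A)\cup\zeta\cup\zeta'$ in place of $O_j$. A vertex of the middle that is near $O$ is near $(\Z^2\setminus A)\cup\zeta$ or near $\zeta'$. Hence the contact number of the middle with $O$ is at most $K^*+\tilde K^*$, and
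\begin{equation}\label{eq:middle}
\big|\E[\Sigma\mid\zeta,\zeta']\big|\le Cn^{1/3}\,\E[K^*+\tilde K^*\mid\zeta,\zeta'].
\end{equation}

The event that $\eta[0,j]$ meets $U$ contributes nothing to \eqref{eq:c}, because $M$ is a martingale. Let $\mathcal U$ be the event that $\eta$ meets $U$ but $\eta[0,j]$ does not. On $\mathcal U$, let $\tau$ and $\tau'$ be the times of the first and last visits to $U$. By \eqref{eq:a} we may replace $M$ by $S$. Write
\[
S_T-S_j=(S_T-S_\tau)+(S_{\tau'}-S_j)-(S_{\tau'}-S_\tau).
\]
For the first term condition on $\eta[0,\tau]$. For the second condition on $\eta[0,j]$ and $\eta[\tau',T]$. For the third condition on $\eta[0,\tau]$ and $\eta[\tau',T]$; this term is zero if $\tau=\tau'$.

In each case the conditioning says only that $\eta$ has a given beginning and end, and it determines $\Psi1_{\mathcal U}$. Each term equals the corresponding $\Sigma$ up to $O(1)$. Now apply \eqref{eq:middle} and \eqref{eq:Kstar}.
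\end{proof}

\section{The quadratic variation: proof of Theorem~\ref{thm:qv}}\label{sec:qv}

For a process $(G_j)$ put $\|G\|^2=N^{-1}\sum_{j\in\Z}\E G_j^2$. In this section $\ell$ is a power of two. We first compare the increments of $M$ and $S$ over $\ell$ steps. The doubling argument is in the spirit of \cite{MW,PU}, with the sum over $j$ taking the place of stationarity.

\begin{lemma}\label{lem:blocks}
For $\ell\le n$ and large $n$,
\[
\big\|(M_{\cdot+\ell}-M_\cdot)-(S_{\cdot+\ell}-S_\cdot)\big\|\le C\ell^{2/5}.
\]
\end{lemma}

\begin{proof}
Write $X(\Lambda)=\sum_{x\in\Lambda}X_x$. If $\Lambda\subset B(\eta_j,3\ell)$ is $\F_j$-measurable, the definition of $R$ gives
\begin{equation}\label{eq:key}
\big|(\E_{j+\ell}-\E_j)X(\Lambda)-X\big(\Lambda\cap\eta[0,j+\ell]\setminus\eta[0,j]\big)\big|\le R_j(4\ell)+R_{j+\ell}(4\ell).
\end{equation}
Only times $j\ge-2\ell$ matter below. Over these times the right side has norm at most $C\ell^{2/5}$, by \eqref{eq:b}.

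Let $\Lambda_j^\ell=B(\eta_j,\ell)$, which contains the next $\ell$ steps. Put
\[
G_j^\ell=(\E_{j+\ell}-\E_j)\,X(\Z^2\setminus\Lambda_j^\ell).
\]
By \eqref{eq:key} with $\Lambda=\Lambda_j^\ell$, it suffices to show that $\|G^\ell\|\le C\ell^{2/5}$.

Splitting the time interval at $j+\ell$ writes $G_j^{2\ell}$ as a sum of two orthogonal terms. The first differs from $G_j^\ell$ by the increment for the set $\Lambda_j^{2\ell}\setminus\Lambda_j^\ell$. The second differs from $G_{j+\ell}^\ell$ by the increment for the set $\Lambda_j^{2\ell}\setminus\Lambda_{j+\ell}^\ell$. Neither set is visited during the corresponding $\ell$ steps. So by \eqref{eq:key} each of the two terms has norm at least $\|G^\ell\|-C\ell^{2/5}$. Hence
\[
\|G^\ell\|\le2^{-1/2}\|G^{2\ell}\|+C\ell^{2/5}.
\]
We have $G^\ell=0$ once $\ell\ge\diam A$. Iterating, and using $2/5<1/2$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qv}]
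The increments of $S$ are bounded, so Lemma~\ref{lem:blocks} with $\ell=1$ gives $\E V_T\le CN$. With Doob's inequality and \eqref{eq:a}, this yields
\begin{equation}\label{eq:LLN}
\E\sup_jS_j^2\le CN.
\end{equation}
This holds for every local observable, with a constant depending on the observable. By \eqref{eq:a}, the variable $\xi^*=\max_j|\xi_j|$ satisfies $\E(\xi^*)^2=o(N)$.

Fix $\ell$. Expanding the squares gives
\[
\sum_{j\le J}(M_{j+\ell}-M_j)^2=\ell V_J+2\sum_{j\le J}\xi_j\sum_{i=1}^{\ell-1}(\ell-i)\xi_{j-i}+O\big(\ell^3(\xi^*)^2\big).
\]
The double sum is a martingale in $J$. By the Davis inequality, its maximum has mean at most $C\ell^2\E[\xi^*V_T^{1/2}]=o(N)$.

Next, $\|M_{\cdot+\ell}-M_\cdot\|\le C\ell^{1/2}$ by orthogonality. Lemma~\ref{lem:blocks} and the Cauchy--Schwarz inequality give
\[
\E\sum_j\big|(M_{j+\ell}-M_j)^2-(S_{j+\ell}-S_j)^2\big|\le C\ell^{9/10}N.
\]

Finally, define
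\[
f_\ell(\eta,\eta_j)=\frac12\Big(\sum_{i=1}^\ell X_{\eta_{j+i}}\Big)^2+\frac12\Big(\sum_{i=1}^\ell X_{\eta_{j-i}}\Big)^2,
\]
omitting indices outside $[0,T]$. This does not depend on the orientation of $\eta$, so it is a local observable. Its partial sums differ from those of $(S_{j+\ell}-S_j)^2$ by at most a constant depending on $\ell$. Applying \eqref{eq:LLN} to $f_\ell$ and combining the last three steps, we obtain
\begin{equation}\label{eq:final}
\limsup_{n\to\infty}\frac1N\,\E\sup_{J\ge0}\Big|V_J-\frac{c(f_\ell)}\ell(J\wedge T)\Big|\le C\ell^{-1/10}.
\end{equation}

The squares, with $N=n^{5/4}$, form a regular sequence with $\E T\asymp N$, by \eqref{eq:lower} and Theorem~\ref{thm:onepoint}. For them \eqref{eq:final} shows that $c(f_\ell)/\ell$ is a Cauchy sequence. Put
\[
\sigma(f)^2=\lim_{\ell\to\infty}c(f_\ell)/\ell.
\]
The numbers $c(f_\ell)$ do not depend on the domains. Letting $\ell\to\infty$ in \eqref{eq:final} proves the theorem for every regular sequence.
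\end{proof}

\section{Positivity of the variance: proof of Proposition~\ref{prop:var}}\label{sec:var}

We work in the squares, where $\Var S_T/\E T\to\sigma(f)^2$ by Theorem~\ref{thm:discrete}(i).

Suppose every detour has zero excess. Extending $\eta$ along the real axis in both directions produces a detour. The extension changes $X_x$ at only boundedly many points $x$ of the square. So $S_T$ is within $O(1)$ of a deterministic number, and $\sigma(f)=0$.

Suppose instead that a detour $\zeta$ has excess $\delta\ne0$. Choose $\ell$ so that $\zeta$ agrees with the axis outside $B_{\ell-2k-2}$. We build two walks that seal off $B_\ell$. Each starts at $\ell+1+i$ and follows the upper half of the ring $\{|z|=\ell+1\}$ to $-\ell-1$. It then crosses to $\ell+1$, and follows the lower half of the ring to $-\ell-1-i$. The first walk crosses along the axis and the second along $\zeta$. Both cover the whole ring. We say that $\eta$ has a \emph{cage} at $x$ if it traverses the translate by $x$ of one of these walks, in either direction.

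Let $x\in B_{n/2}$, and condition on the ends outside $B(x,\ell+2)$. By \eqref{eq:lower}, with probability at least $cn^{-3/4}$ the path meets this box and its first and last vertices there are distinct. Two distinct vertices of a cycle can be joined to any two distinct vertices of that cycle by disjoint arcs. Applying this to the cycle $\{|z-x|=\ell+2\}$, we find a possible middle that stays in the box and has a cage at $x$. Since $\hat p\ge p$ and $H_{A'}\le1$, it has conditional probability at least $c$.

So the expected number of cages is at least $cn^{5/4}$. With a smaller $c$, the same is true for the cages centered in some coset of $(2\ell+5)\Z^2$, and these are disjoint.

Condition on the positions of the cages in that coset and on the path outside their interiors. A loop that meets the interior of a cage but not its ring stays in that interior. Therefore $\hat p$ factorizes over the cages. Their crossings are conditionally independent, and each takes its two values with fixed positive probabilities. Changing one crossing changes $S_T$ by $\pm\delta$, whatever the others are. Hence $\Var S_T\ge c\delta^2n^{5/4}$, and $\sigma(f)>0$. \qed

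\end{document}
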